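\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\widetilde}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\d}{\mathrm{d}}

\title[Localization up to the capacity threshold]{Anderson localization in small random potential: up to the capacity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

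\begin{abstract}
Let $H=-\triangle+\beta V$ on $\Z^d$, $d\ge3$, where $V$ is i.i.d.\ and nonnegative. Mountford and Mourrat conjectured that if $V$ has a density and infinite mean, then for small $\beta$ the operator $H$ is localized below an explicit energy, the mean capacity of a site. We prove this whenever $\log(2+V)$ has finite moments, and we show that the density is not needed: the result holds for every such non-constant $V$, including Bernoulli variables. We also obtain dynamical localization and an explicit decay rate for the eigenfunctions, and we show that the Lifshitz regime ends at the conjectured energy.
\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge3$, and let $\triangle f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$ be the discrete Laplacian on $\Z^d$. Under $\P$, let $(V(x))_{x\in\Z^d}$ be independent variables with a common law $\mu$ on $[0,+\infty)$. We study the Anderson Hamiltonian
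$$
H_\beta=-\triangle+\beta V,
$$
and ask how far above the bottom of the spectrum its eigenfunctions remain localized when $\beta>0$ is small.

For bounded potentials with a regular law, localization holds up to the energy $(1-o(1))\beta\,\E[V]$, see \cite{Wa,Kl}. Mountford and Mourrat \cite{MM1,MM2} computed the small-$\beta$ asymptotics of the Lyapunov exponents of a random walk in a potential with infinite mean. Their computation led them to the quantity
\begin{equation}\label{defJ}
J_\beta=\int t(\beta z)\,\d\mu(z),\qquad t(w)=\Big(\frac1{q_d}+\frac1w\Big)^{-1},\quad t(0)=0,
\end{equation}
where $q_d$ is the escape probability of the simple random walk. They conjectured \cite[Section~1]{MM1} that for absolutely continuous $\mu$, localization holds up to $(1-o(1))J_\beta$.

Our main result establishes this under a logarithmic condition on the tail of $\mu$, and with no regularity assumption. Throughout, we write
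$$
\theta=\frac1{25d},\qquad J_\beta^-=J_\beta-J_\beta^{1+\theta}.
$$

\begin{thm}\label{t:main}
Assume that $\mu$ is not a Dirac mass and that
\begin{equation}\label{logmom}
\int\log^p(2+z)\,\d\mu(z)<\infty\quad\text{for every }p\ge1.
\end{equation}
For every small enough $\beta$, the following holds.
\begin{enumerate}
\item Almost surely, the spectrum of $H_\beta$ in $[0,J_\beta^-)$ is pure point.
\item Almost surely, every eigenfunction $\psi$ with eigenvalue $E<J_\beta^-$ satisfies
$$
\limsup_{|x|\to\infty}\frac{\log|\psi(x)|}{|x|}\le-\sqrt{2d\,(J_\beta^--E)}.
$$
\item For every $E_1<J_\beta^-$ and every $Q>0$,
$$
\sup_{x}\ |x|^Q\ \E\Big[\sup_{s\in\R}\big|\langle\delta_x,e^{-isH_\beta}\1_{[0,E_1]}(H_\beta)\delta_0\rangle\big|\Big]<\infty.
$$
\end{enumerate}
\end{thm}

The next result shows that $J_\beta$ is where the Lifshitz regime ends: within a relative distance $J_\beta^\theta$ of it, the number of states per site passes from stretched exponential to polynomial size. Let $N_\beta$ be the integrated density of states of $H_\beta$.

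\begin{thm}\label{t:ids}
For every $\mu\neq\delta_0$ and every small enough $\beta$,
$$
N_\beta\big(J_\beta-J_\beta^{1+\theta}\big)\le\exp\big(-J_\beta^{-\theta}\big),\qquad
N_\beta\big(J_\beta+J_\beta^{1+\theta}\big)\ge J_\beta^{d+1}.
$$
\end{thm}

\begin{rem}
As $\beta\to0$, we have $J_\beta\to0$ and $J_\beta/\beta\to\E[V]\in(0,+\infty]$. Since the spectrum of $H_\beta$ starts at $\beta\inf\operatorname{supp}\mu$, the interval in Theorem~\ref{t:main} does contain spectrum. If $\mu((z,\infty))\sim z^{-a}$ with $0<a<1$, then $J_\beta\sim q_d^{1-a}\beta^a\,\pi a/\sin(\pi a)$. At $E=0$, the rate in part (2) is equivalent to $\sqrt{2dJ_\beta}$, the rate found in \cite[Section~6]{MM1} for the averaged Green function.
\end{rem}

\begin{rem}
The conjecture in \cite{MM1} has no tail condition, and we do not remove \eqref{logmom} entirely. It holds as soon as $\E[V^a]<\infty$ for some $a>0$. When $\mu$ has a bounded density, a moment of $\log\log V$ suffices (Proposition~\ref{p:density}). We do not prove that there are extended states above $J_\beta$.
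\end{rem}

The proofs never use that the potential is a multiple of a fixed field. From now on, $W$ is an i.i.d.\ field with law $\nu$ on $[0,+\infty)$, and
$$
H=-\triangle+W,\qquad J=\int t\,\d\nu,\qquad J^-=J-J^{1+\theta}.
$$
Theorem~\ref{t:main} is a special case of the following uniform statement.

\begin{thm}\label{t:unif}
Let $(M_p)_{p\ge1}$ be finite constants. There exists $J_0>0$, depending only on $d$ and $(M_p)$, such that the following holds. If $0<J\le J_0$ and
\begin{align}
\nu([a-J^2,a+J^2])&\le1-J^2&&\text{for every }a\in\R,\label{nondeg}\\
\textstyle\int\log^p(2+w)\,\d\nu(w)&\le M_p&&\text{for every }p\ge1,\label{tails}
\end{align}
then the three conclusions of Theorem~\ref{t:main} hold for $H$ and $J^-$.
\end{thm}

Let us describe the two mechanisms behind these results. The first one explains the value of $J$. If the potential equals $w$ at the origin and vanishes elsewhere, then the solution of $Hu=0$ that tends to $1$ at infinity is $1$ minus $t(w)$ times the Green function of the walk. In other words, the site carries the charge $t(w)$, its capacity. When the charges are small on average, they hardly screen one another, and they act like the constant potential $J$. We make this precise by writing down a positive supersolution. It shows that a typical box of polynomial size has no eigenvalue below $J^-$.

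In infinite volume there are rare wells that do have such eigenvalues, and one must show that they seldom resonate with a given energy. With a regular law this is Wegner's estimate. Here we use the surroundings of the well instead. A resonant state decays exponentially away from the well, so the influences of the surrounding sites on the resonance take many different orders of magnitude. If we resample one of these sites, the new distance to resonance reveals the order of magnitude of its influence. A resonant configuration can thus be changed in many ways, while the change can be traced back in comparatively few. A counting argument then shows that resonances are rare.

\medskip
\noindent\textbf{Related works.}
For bounded potentials with a regular law, the interval of \cite{Wa} was enlarged by Klopp \cite{Kl}, and by Elgart \cite{El} when $d=3$. In that setting, Elgart's error term is finer than ours. Potentials of low density were considered by Hoecker-Escuti \cite{HE}, and heavy tails in dimension one by Hurtado \cite{Hu}. The replacement of small obstacles by their capacity is classical in homogenization \cite{RT}.

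For singular laws, localization was proved in dimension one in \cite{CKM}. Near the bottom of the spectrum, it was proved in the continuum by Bourgain and Kenig \cite{BK} (see also \cite{GK2}), on $\Z^2$ by Ding and Smart \cite{DS}, and on $\Z^3$ by Li and Zhang \cite{LZ}. Recently, Li, Liu and Zhang \cite{LLZ} covered $\Z^d$ for every $d\ge2$ and every non-degenerate compactly supported law. The existence of \emph{some} interval of localization for Bernoulli potentials is thus due to these authors. To our knowledge, none of these works reaches the threshold $J$. What is new here is this threshold, together with unbounded laws and estimates that are uniform as the disorder vanishes. We do not rely on \cite{LLZ}, and we make no claim about how far our treatment of resonances differs from theirs.

Our induction on scales is the multiscale analysis of \cite{FS,DK}, with good boxes as in \cite{BK}. The stable boxes of Section~\ref{s:wegner} play the role of the free sites of \cite{BK}. The idea of moving an eigenvalue with sites at various distances from it appears in the work of Imbrie \cite{Im}. Lemma~\ref{l:anti} is proved by a weighted version of the multi-valued map argument of statistical mechanics. It replaces the Sperner-type bounds used in \cite{BK,DS,LZ}.

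\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{s:initial} builds the supersolution and deduces the decay of the Green function at polynomial scales. Section~\ref{s:anti} contains the counting argument, and Section~\ref{s:wegner} applies it to resonances. The decay is propagated to all scales in Section~\ref{s:induction}, and Theorem~\ref{t:unif} is proved in Section~\ref{s:loc}. Section~\ref{s:ids} proves Theorem~\ref{t:ids}. Section~\ref{s:ext} deduces Theorem~\ref{t:main} and gives two extensions.

\medskip
\noindent\textbf{Notations.}
The Euclidean and supremum norms of a point are $|x|$ and $\|x\|$, and $B(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$. For finite $B\subseteq\Z^d$, we let $H_B$ be the operator $\1_BH\1_B$ on $\ell^2(B)$, and $\lambda(B)$ be its smallest eigenvalue. The kernel of $G_B=(H_B-z)^{-1}$ is extended by $0$ outside $B\times B$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$. The number $J$ is always assumed positive and small enough.

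\section{Most boxes have no spectrum below the threshold}\label{s:initial}

\subsection{A positive supersolution}
Let $p_k$ be the law at time $k$ of the simple random walk started from $0$, and put
$$
n=\lceil J^{-3/4}\rceil,\qquad g=\sum_{k<n}p_k.
$$
Both $g$ and $p_n$ vanish outside $B(0,n)$, and
\begin{equation}\label{gid}
-\triangle g=\delta_0-p_n,\qquad \sum_xg(x)=n.
\end{equation}
The standard bounds $p_k\le Ck^{-d/2}$ and $\sum_kp_k(x)\le C|x|^{2-d}$ (see \cite[Chapter~1]{La}), together with $\sum_kp_k(0)=1/q_d$, give
\begin{equation}\label{gest}
g(x)\le \frac C{|x|},\qquad p_n\le CJ^{9/8},\qquad 0\le\frac1{q_d}-g(0)\le CJ^{3/8}.
\end{equation}
We write $t_x=t(W(x))$. Note that $0\le t_x<q_d<1$ and $W(x)(1-t_x/q_d)=t_x$.

\begin{prop}\label{p:super}
For every law $\nu$ with $J$ small enough and every finite set $B$,
$$
\P\big[\lambda(B)<J-\tfrac12J^{1+\theta}\big]\le|B|\exp(-2J^{-\theta}).
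$$
\end{prop}

\begin{proof}
Let $\eps=J^{1/(24d)}$ and $\rho=\lceil\eps^{-2}\rceil$. We split the field created at $x$ by the other charges into
$$
\chi(x)=\sum_{0<\|y-x\|\le\rho}g(x-y)t_y,\qquad \chi'(x)=\sum_{\|y-x\|>\rho}g(x-y)t_y.
$$
Each has mean at most $nJ\le2J^{1/4}$. We slightly reduce every charge, and discard those that are screened:
$$
s_x=(1-\eps)\,t_x\,\1_{\{\chi(x)\le\eps/4\}}.
$$

\emph{Step 1: two deviation bounds.} The terms of $\chi'(x)$ are independent and bounded by $C/\rho$. Using $e^u\le1+2u$ on $[0,1]$, we get
\begin{equation}\label{far}
\P[\chi'(x)>\eps/4]\le\exp\big(-\tfrac\rho C(\tfrac\eps4-2nJ)\big)\le e^{-c/\eps}.
\end{equation}
By Markov's inequality, $\P[\chi(x)>\eps/4]\le\eps$. Since $\chi(x)$ is independent of $t_x$, it follows that $\E[s_x]\ge(1-2\eps)J$.

Write $p_n*s(x)=\sum_yX_y$, where $X_y=p_n(x-y)s_y\ge0$. By \eqref{gest}, we have $\sum_y\E[X_y^2]\le CJ^{17/8}$. The $X_y$ are independent within each of the $\kappa=(2\rho+1)^d$ classes modulo $2\rho+1$. As in \cite{Ja}, H\"older's inequality and the bound $e^{-u}\le1-u+u^2/2$ give, for $\gamma>0$,
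$$
\E\big[e^{-\gamma\sum X_y}\big]\le\exp\Big(-\gamma\sum\E[X_y]+\frac{\kappa\gamma^2}2\sum\E[X_y^2]\Big).
$$
We optimize over $\gamma$, and use $\kappa\le C\eps^{-2d}$ and $J^{-1/8}=\eps^{-3d}$, to obtain
\begin{equation}\label{mean}
\P[p_n*s(x)<(1-3\eps)J]\le\exp(-c\,\eps^{2d+2}J^{-1/8})\le e^{-c/\eps}.
\end{equation}
Let $B^+=B+B(0,n)$. Outside an event of probability at most $|B|\exp(-2J^{-\theta})$, neither of the events in \eqref{far} and \eqref{mean} occurs for any $x\in B^+$. We assume this from now on.

\emph{Step 2: the supersolution.} Let $\bar s=s\1_{B^+}$ and $u=1-g*\bar s$. At a site where $\bar s_x>0$,
$$
u(x)\ge1-(1-\eps)\frac{t_x}{q_d}-\frac\eps2=(1-\eps)\Big(1-\frac{t_x}{q_d}\Big)+\frac\eps2.
$$
At such a site, we thus have $u(x)\ge\eps/2$ and $W(x)u(x)\ge\bar s_x$. By \eqref{gid}, the finitely supported function $g*\bar s$ is subharmonic off the support of $\bar s$. If it is not zero, it therefore attains its maximum on this support. Hence $\eps/2\le u\le1$ and $Wu\ge\bar s$ everywhere. On $B$, we deduce that
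$$
H_B(u\1_B)\ge Hu=p_n*\bar s-\bar s+Wu\ge p_n*s\ge(1-3\eps)J\,u.
$$
Pairing with a nonnegative ground state of $H_B$ gives $\lambda(B)\ge(1-3\eps)J$. This suffices, since $3\eps\le J^\theta/2$.
\end{proof}

\subsection{Good boxes}
Until the end of Section~\ref{s:induction}, we fix
\begin{equation}\label{param}
z=E+i\eta,\qquad 0\le E\le J^-,\quad 0<\eta\le\tfrac12,\qquad 0\le m\le\sqrt{2d(J^--E)}.
\end{equation}
All estimates are uniform in these parameters.

For an integer $\ell$, an \emph{$\ell$-box} is a product of $d$ intervals of $\Z$, each having between $\ell+1$ and $2\ell+1$ points. We call an $\ell$-box $B$ \emph{good} if
\begin{equation}\label{good}
|G_B(x,y)|\le\exp\big(\ell^{1/2}-(m+\ell^{-1/4})|x-y|\big)\quad\text{for all }x,y\in B.
\end{equation}
Let $\fp(\ell)$ be the maximum, over $\ell$-boxes, of the probability of not being good.

\begin{cor}\label{c:initial}
If $\ell\ge J^{-8}$, then $\fp(\ell)\le(2\ell+1)^d\exp(-2J^{-\theta})$.
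\end{cor}

\begin{proof}
We use the argument of Combes and Thomas \cite{CT}. Assume that $\lambda(B)\ge J^-+J^{1+\theta}/2$, and let $h\in\R^d$ satisfy $|h|=m+\ell^{-1/4}$. Since $\ell^{-1/4}\le J^2$,
$$
\frac1d\sum_{j=1}^d(\cosh h_j-1)\le\frac{|h|^2}{2d}+|h|^4\le J^--E+CJ^2.
$$
The Hermitian part of $e^{h\cdot x}(H_B-z)e^{-h\cdot x}$ is at least $\lambda(B)-E$ minus the left-hand side, hence at least $J^2$. It follows that $|G_B(x,y)|\le J^{-2}e^{-h\cdot(x-y)}$. Choosing $h$ parallel to $x-y$ yields \eqref{good}.
\end{proof}

If $B\subseteq\Lambda$ and $(H_\Lambda-z)\psi=f$ on $B$, then for $x\in B$,
\begin{equation}\label{poisson}
\psi(x)=G_Bf(x)+\frac1{2d}\sum_{u\in B,\ v\in\Lambda\setminus B,\ u\sim v}G_B(x,u)\psi(v).
\end{equation}
When $\Lambda$ is an $r$-box with $r\ge\ell$ and $x\in\Lambda$, the set
$$
B_x=B(x,\ell)\cap\Lambda
$$
is an $\ell$-box. We abbreviate
$$
\Theta=\ell^{1/2},\qquad\zeta=\exp(-\ell^{3/4}/2),
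$$
so that $\zeta e^{K\Theta}\to0$ as $\ell\to\infty$ for every fixed $K$. If $\ell$ is large, $B_x$ is good and $(H_\Lambda-z)\psi=f$ on $B_x$, then \eqref{poisson} gives
\begin{equation}\label{onestep}
|\psi(x)-G_{B_x}f(x)|\le\zeta\,\max\{|\psi(v)|:v\in\Lambda,\ \|v-x\|=\ell+1\}.
\end{equation}

\section{A function with many scales of influence is rarely small}\label{s:anti}

Let $\td W$ be an independent copy of $W$, and let $\omega=(W,\td W)$. For finite $F\subseteq\Z^d$, we obtain $\omega^F$ from $\omega$ by exchanging $W(x)$ and $\td W(x)$ at every $x\in F$. This operation preserves the law of $\omega$. For a complex measurable function $\Phi$ of $\omega$, let
$$
\partial_x\Phi(\omega)=\Phi(\omega^{\{x\}})-\Phi(\omega),\qquad I_x(\omega)=|\partial_x\Phi(\omega)|.
$$
We call $I_x$ the \emph{influence} of $x$. A set is \emph{separated} if any two of its points satisfy $\|x-y\|>\ell$.

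\begin{lem}\label{l:anti}
Let $T\subseteq\Z^d$ be finite, let $k,\ell,M$ be positive integers, and put $\Gamma=400k|T|^2$. Let $\mathcal A$ be the set of $\omega$ with the following two properties.
\begin{itemize}
\item[(a)] For every separated $F\subseteq T$ with $1\le|F|\le k+1$,
$$
\Big|\Phi(\omega^F)-\Phi(\omega)-\sum_{x\in F}\partial_x\Phi(\omega)\Big|\le\frac1{100}\max_{x\in F}I_x(\omega).
$$
\item[(b)] There are $x_1,\dots,x_M\in T$ such that $I_{x_1}(\omega)>\Gamma|\Phi(\omega)|$ and $I_{x_{j+1}}(\omega)\ge\Gamma I_{x_j}(\omega)$ for every $j<M$.
\end{itemize}
Then
$$
\P[\mathcal A]\le\Big(\frac{4k^2(2\ell+1)^d}{M}\Big)^k.
$$
\end{lem}

\begin{proof}
Let $b=k(2\ell+1)^d$. We may assume that $M\ge4b$.

\emph{Step 1: choosing the sites to exchange.} Fix $\omega\in\mathcal A$. A site $x\in T$ is at \emph{level} $j\in\Z$ if $2^j\le I_x(\omega)<2^{j+1}$. Let $n_j$ be the number of sites at level $j$. Call $j$ a \emph{peak} if $n_j\ge1$ and $n_{j\pm1}\le2n_j$.

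From an occupied level that is not a peak, one can move to an adjacent level with more than twice as many sites. A peak is reached after at most $\log_2|T|$ moves. Starting from the levels of $x_1,\dots,x_M$, we select $M$ peaks in this way, by a fixed rule. The influences in the $j$-th peak are within a factor $2|T|$ of $I_{x_j}$. Consequently, influences in distinct selected peaks differ by a factor at least $100k$, and all of them exceed $100k|\Phi(\omega)|$.

Give a site in a selected peak $j$ the weight $\pi_\omega(x)=1/n_j$. Call $F$ \emph{admissible} for $\omega$ if it is separated and its points lie in distinct selected peaks. Let $\pi_\omega(F)=\prod_{x\in F}\pi_\omega(x)$ in this case. Let $\pi_\omega(F)=0$ if $F$ is not admissible, and also if $\omega\notin\mathcal A$.

Each selected peak has total weight $1$, and each site has weight at most $1$. When the $k$ points of an admissible set are chosen one after the other, a weight at least $M-k-b\ge M/2$ is thus available at each step. Hence
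\begin{equation}\label{out}
\sum_{|F|=k}\pi_\omega(F)\ge\frac{(M/2)^k}{k!}\qquad(\omega\in\mathcal A).
\end{equation}

\emph{Step 2: tracing the exchange back.} For an arbitrary $\omega'$, let
$$
S_j(\omega')=\sum_{|F|=j}\pi_{(\omega')^F}(F).
$$
We claim that $S_j\le(2b)^j$ for $0\le j\le k$. This is clear for $j=0$. Let $j\ge1$. A nonzero term corresponds to a pair $(\omega,F)$ such that $\omega\in\mathcal A$, $F$ is admissible for $\omega$, and $\omega^F=\omega'$. The \emph{top} of the pair is the site $x\in F$ with the largest $I_x(\omega)$. Let $\mathcal X$ be the set of the tops of all such pairs.

For a pair $(\omega,F)$ with top $x$, property (a), applied to $F$ and to $F\setminus\{x\}$, shows that
\begin{equation}\label{top}
\text{both }|\Phi(\omega')|\text{ and }I_x(\omega')\text{ lie in }[0.98\,I_x(\omega),\,1.02\,I_x(\omega)].
\end{equation}
Keep this pair fixed, and let $y\in\mathcal X$. We use \eqref{top} both for this pair and for a pair with top $y$. Since $\Phi(\omega')$ is the same for the two, we find that
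$$
0.9\,I_x(\omega)\le I_y(\omega')\le1.1\,I_x(\omega).
$$
Suppose moreover that $y$ is at distance more than $\ell$ from $F$; this excludes at most $b$ sites. Property (a), applied to $F\cup\{y\}$ and to $F$, gives
$$
|I_y(\omega')-I_y(\omega)|\le\tfrac1{50}\max(I_x(\omega),I_y(\omega)).
$$
Therefore $I_y(\omega)$ is within a factor $2$ of $I_x(\omega)$. In the configuration $\omega$, the site $y$ thus lies at the level of $x$ or at an adjacent one. As the level of $x$ is a peak, there are at most $5/\pi_\omega(x)$ such sites. We have shown that
$$
|\mathcal X|\le b+\frac5{\pi_\omega(x)}\le\frac{2b}{\pi_\omega(x)}.
$$
Finally, $(\omega,F\setminus\{x\})$ is a pair contributing to $S_{j-1}((\omega')^{\{x\}})$. Summing according to the top, we obtain
$$
S_j(\omega')\le\sum_{x\in\mathcal X}\frac{2b}{|\mathcal X|}\,S_{j-1}\big((\omega')^{\{x\}}\big),
$$
and the claim follows by induction.

\emph{Step 3: conclusion.} Exchanges preserve the law of $\omega$, so the left-hand side of \eqref{out} has expectation $\E[S_k]\le(2b)^k$. Hence $\P[\mathcal A]\le k!\,(4b/M)^k\le(4kb/M)^k$.
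\end{proof}

\section{Resonances are rare}\label{s:wegner}

In this section and the next, we assume \eqref{nondeg} and \eqref{tails}, and we set
$$
A=4d+14,\qquad Q_0=d(A+1)+2.
$$
Given an exponent $Q$, ``$\ell$ large'' means that $\ell$ exceeds a constant depending only on $d$, $Q$ and $(M_p)$. The integers $K$ and $k$ below depend only on $d$ and $Q$.

\begin{prop}\label{p:wegner}
Let $Q>0$. Assume that $\ell\ge J^{-2}$ is large and that $\fp(\ell)\le\ell^{-Q_0}$. If $\Lambda$ is an $R$-box with $\ell^{2d+6}\le R\le\ell^{2d+7}$, then
$$
\P\Big[\max_{x,y}|G_\Lambda(x,y)|>\exp(\ell^{2d+5})\Big]\le\ell^{-Q}.
$$
\end{prop}

The bad part of $\Lambda$ may carry many resonant states at once. To treat them one at a time, we first make this part absorbing, and then remove the absorption site by site.

\subsection{Bad boxes are few}
An $\ell$-box $B$ is \emph{stable} if it is good, and if it remains good when $W(x)$ is replaced by $\td W(x)$ at any single site $x\in B$. A \emph{$K$-core} of $\Lambda$ is the intersection of $\Lambda$ with a union of at most $K$ boxes $B(c,2\ell)$, $c\in\Lambda$.

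\begin{lem}\label{l:core}
Assume that $\ell$ is large and that $\fp(\ell)\le\ell^{-Q_0}$. Let $\Lambda$ be an $r$-box with $\ell\le r\le2\ell^A$. With probability at least $1-\ell^{-K}$, there is a $K$-core $\cC$ such that $B_x$ is stable for every $x\in\Lambda\setminus\cC$.
\end{lem}

\begin{proof}
A box is unstable with probability at most $2(2\ell+1)^d\ell^{-Q_0}\le1/(\ell|\Lambda|)$, and disjoint boxes are independent. The probability that $K+1$ of the boxes $B_x$ are disjoint and unstable is thus at most $\ell^{-K-1}$. Otherwise, the centres of a maximal disjoint family of unstable boxes $B_x$ define a suitable core.
\end{proof}

\subsection{An absorbing core}
Fix $\Lambda$ as in Proposition~\ref{p:wegner}, and fix a deterministic $K$-core $\cC=\{y_1,\dots,y_{|\cC|}\}$. Let $\mathcal S$ be the event that $B_x$ is stable for every $x\in\Lambda\setminus\cC$, and that $W,\td W\le e^\Theta$ on $\Lambda$. For $0\le j\le|\cC|$, define
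$$
G_j=\big(H_\Lambda-z-i\1_{\{y_{j+1},\dots,y_{|\cC|}\}}\big)^{-1}.
$$
These inverses exist for every potential, because $\eta>0$. They are symmetric matrices, and the last one is $G_\Lambda$. Let
$$
T_\rho=\{x\in\Lambda:\|x-y\|>\rho\text{ for all }y\in\cC\},\qquad D=\ell^{d+4}.
$$
We say that $G_j$ is \emph{calm} if $|G_j(x,y)|\le e^{3\Theta}$ for all $x,y\in T_{jD}$.

\begin{lem}\label{l:calm0}
On $\mathcal S$, the matrix $G_0$ is calm.
\end{lem}

\begin{proof}
Let $\psi=G_0\delta_y$ and $s=\max|\psi|$, so that $(H_\Lambda-z)\psi=\delta_y+i\1_\cC\psi$. Pairing with $\psi$ and taking imaginary parts gives $\sum_{x\in\cC}|\psi(x)|^2\le s$. For $x\notin\cC$, we deduce from \eqref{onestep} that $|\psi(x)|\le e^\Theta(1+|\cC|\sqrt s)+s/2$. This bound also holds for $x\in\cC$. Hence $s\le4e^\Theta+4e^{2\Theta}|\cC|^2\le e^{3\Theta}$.
\end{proof}

\subsection{Removing the absorption at one site}

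\begin{lem}\label{l:calm}
Let $k$ be a fixed integer and let $\ell\ge J^{-2}$ be large. For $1\le j\le|\cC|$,
$$
\P\big[\mathcal S,\ G_{j-1}\text{ is calm},\ G_j\text{ is not calm}\big]\le\big(4k^23^d/\ell\big)^k+e^{-\ell}.
$$
\end{lem}

\begin{proof}
We write
$$
G=G_{j-1},\qquad\phi=G\delta_{y_j},\qquad\Phi=G(y_j,y_j)-i,\qquad T=T_{(j-1)D+\ell+1}.
$$
The rank-one perturbation formula reads
\begin{equation}\label{rankone}
G_j(x,y)=G(x,y)-\phi(x)\phi(y)/\Phi.
\end{equation}
We will apply Lemma~\ref{l:anti} to the function $\Phi$ and the deterministic set $T$. Assume that the event in the statement occurs.

\emph{Step 1: $G$ is local on $T$.} For $x\in T$, the box $B_x$ is stable and does not meet $\cC$. Since $G$ is calm, \eqref{onestep} gives
\begin{equation}\label{local}
|G(x,y)-G_{B_x}(x,y)|\le\zeta e^{3\Theta}\qquad(x,y\in T).
\end{equation}
In particular, $|G(x,y)|\le2e^\Theta$ for $x,y\in T$, and $|G(x,y)|\le\zeta e^{3\Theta}$ if moreover $\|x-y\|>\ell$.

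\emph{Step 2: the effect of one exchange.} Let $w_x=\td W(x)-W(x)$ and
$$
\tau_x=\frac{w_x}{1+w_xG(x,x)},\qquad\text{so that}\qquad\partial_x\Phi=-\tau_x\phi(x)^2.
$$
Let $x\in T$, and define $\tau'_x$ in the same way with $G_{B_x}$ in place of $G$. Then $\tau'_x=w_x-w_x^2G'_{B_x}(x,x)$, where $G'_{B_x}$ is the Green function after the exchange at $x$. By stability, $|\tau'_x|\le2e^{3\Theta}$. If $w_x\ne0$, then $|1/\tau_x-1/\tau'_x|\le\zeta e^{3\Theta}$ by \eqref{local}. Therefore
\begin{equation}\label{tauup}
|\tau_x|\le e^{4\Theta}\qquad(x\in T).
\end{equation}
Call $x$ \emph{active} if $|w_x|>1/\ell$. For such a site, $|1/\tau_x|\le\ell+2e^\Theta$, and thus
\begin{equation}\label{taulow}
|\tau_x|\ge e^{-2\Theta}\qquad(x\in T\text{ active}).
\end{equation}

\emph{Step 3: separated exchanges add up.} Let $F\subseteq T$ be separated, with $|F|\le k+1$. Choose square roots of the $\tau_x$, and for $x,y\in F$ put
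$$
v_x=\sqrt{\tau_x}\,\phi(x),\qquad O_{xy}=\sqrt{\tau_x}\,G(x,y)\sqrt{\tau_y}\ \1_{x\ne y}.
$$
The finite-rank perturbation formula gives
$$
\Phi(\omega^F)-\Phi(\omega)=-v^{\mathsf T}(1+O)^{-1}v.
$$
By Step 1 and \eqref{tauup}, the operator norm of $O$ is at most $(k+1)\zeta e^{7\Theta}$. Since $-v_x^2=\partial_x\Phi$, the left-hand side in property (a) of Lemma~\ref{l:anti} is at most $2(k+1)^2\zeta e^{7\Theta}\max_{x\in F}I_x$. Property (a) thus holds.

\emph{Step 4: there are many scales of influence.} As $G_j$ is not calm, \eqref{rankone} and Step 1 provide a site $x_0\in T_{jD}$ with $|\phi(x_0)|^2>|\Phi|$. The function $\phi$ solves $(H_\Lambda-z)\phi=0$ off $\cC$. By \eqref{onestep}, for every $x\in T$ with $\phi(x)\ne0$, there is a site at distance $\ell+1$ from $x$ where $|\phi|$ is at least $|\phi(x)|/\zeta$. We can iterate this $N=\lfloor D/(\ell+1)\rfloor-1\ge\ell^{d+3}/2$ times without leaving $T$. We obtain $x_0,\dots,x_N\in T$ such that
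\begin{equation}\label{chain}
|\phi(x_0)|^2>|\Phi|,\qquad|\phi(x_{a+1})|\ge|\phi(x_a)|/\zeta\quad(0\le a<N).
\end{equation}

The conditions \eqref{chain} involve $W$ only. Whenever a sequence in $T$ satisfies them, select one as a function of $W$. Its sites are distinct. Given $W$, they are active independently, each with probability at least $J^2\ge1/\ell$ by \eqref{nondeg}. By the Chernoff bound, the probability that such a sequence exists and that fewer than $M=\ell^{d+1}$ of $x_1,\dots,x_N$ are active is at most $e^{-\ell}$.

Outside this event, consider the active sites among $x_1,\dots,x_N$. By \eqref{tauup}, \eqref{taulow} and \eqref{chain}, their influences exceed $|\Phi|/\zeta$, and they increase by a factor at least $\zeta^{-2}e^{-6\Theta}\ge1/\zeta$ from each to the next. Since $1/\zeta\ge400k|T|^2$, property (b) holds. Lemma~\ref{l:anti} completes the proof.
\end{proof}

\subsection{Back inside the core}

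\begin{proof}[Proof of Proposition~\ref{p:wegner}]
Take an integer $K\ge Q+1$. By \eqref{tails} with $p$ large enough, the probability that $W$ or $\td W$ exceeds $e^\Theta$ somewhere in $\Lambda$ is at most $\ell^{-Q-1}$. By Lemma~\ref{l:core}, the event $\mathcal S$ thus holds for some $K$-core, except with probability $2\ell^{-Q-1}$.

The number of pairs $(\cC,j)$ is bounded by a power of $\ell$ that depends only on $d$ and $K$. We choose $k$ large compared with this power and with $Q$, and use Lemmas~\ref{l:calm0} and~\ref{l:calm} with a union bound. With probability at least $1-\ell^{-Q}$, we then have $W\le e^\Theta$ on $\Lambda$, and for some $K$-core $\cC$,
\begin{equation}\label{outside}
|G_\Lambda(x,y)|\le e^{3\Theta}\quad\text{for all }x,y\in T^*:=T_{|\cC|D}.
\end{equation}

The rest is deterministic. The first coordinate of the points of $\Lambda\setminus T^*$ takes at most $s=K(2|\cC|D+4\ell+1)$ values, and $s\le C_K\ell^{2d+4}$. Let $\psi=G_\Lambda\delta_y$ and $\Psi=\max(|\psi|,1)$. Let $e$ be plus or minus the first coordinate vector. If $x$ and $x+e$ are in $\Lambda$, then the equation at $x+e$ expresses $\psi(x)$ in terms of the values of $\psi$ at $x+e$ and at its other neighbours. As $W\le e^\Theta$, there is $x'\in\Lambda$ such that
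$$
(x'-x)\cdot e\in\{1,2\}\quad\text{and}\quad\Psi(x)\le e^{2\Theta}\Psi(x').
$$
Given $x$, choose the sign of $e$ so that $\Lambda$ extends at least $R/2>2s$ from $x$ in direction $e$. Iterating the last bound, we reach $T^*$ in at most $s$ steps. Hence $\max_\Lambda\Psi\le e^{2s\Theta}\max_{T^*}\Psi$.

We apply this first for $y\in T^*$, using \eqref{outside}. By the symmetry of $G_\Lambda$, we can then apply it for arbitrary $y$. This gives $\max|G_\Lambda|\le e^{3\Theta+4s\Theta}\le\exp(\ell^{2d+5})$.
\end{proof}

\section{From one scale to the next}\label{s:induction}

\begin{prop}\label{p:step}
Let $Q>0$. If $\ell\ge J^{-2}$ is large and $\fp(\ell)\le\ell^{-Q_0}$, then $\fp(r)\le r^{-Q}$ for every $r$ with $\ell^A\le r\le2\ell^A$.
\end{prop}

\begin{proof}
Let $\Lambda$ be an $r$-box, let $K\ge AQ+1$, and put $R_1=\ell^{2d+6}$. We use Lemma~\ref{l:core}, and Proposition~\ref{p:wegner} with a sufficiently large exponent. With probability at least $1-r^{-Q}$, the following two properties hold.
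\begin{itemize}
\item[(i)] There is a $K$-core $\cC$ such that $B_x$ is good for every $x\in\Lambda\setminus\cC$.
\item[(ii)] For every $x\in\Lambda$ and $R_1\le R\le(3K+2)R_1$, all entries of $G_{B(x,R)\cap\Lambda}$ are bounded by $\exp(\ell^{2d+5})$.
\end{itemize}
We show that they force $\Lambda$ to be good, by a maximum principle with a weight that ignores the cores.

Fix $y\in\Lambda$, and let $R_2=4d(K+1)R_1$. Let $Z$ be the union of the intervals $[\,|c-y|-R_2,\,|c-y|+R_2]$ over the centres $c$ of $\cC$. For $x\in\R^d$, define
$$
U(x)=\operatorname{Leb}\big([0,|x-y|]\setminus Z\big)-\big(R_1-\dist(x,\cC)\big)_+,
$$
with the Euclidean distance. The first term is constant on the ball of radius $R_2$ around each centre, and the second term is supported in the interior of these balls. Hence $U$ is $1$-Lipschitz. Moreover,
\begin{equation}\label{Ubound}
|x-y|-(2K+1)R_2\le U(x)\le|x-y|.
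\end{equation}
Let $m'=m+\ell^{-1/4}/2\le2$, and let
$$
S=\max_{x\in\Lambda}e^{m'U(x)}|G_\Lambda(x,y)|.
$$
Let $x$ attain this maximum. If $x\notin\cC$, we apply \eqref{poisson} in the good box $B_x$. By \eqref{good} and \eqref{Ubound},
$$
S\le e^\Theta+(2\ell+1)^de^{2+\Theta}\zeta\,S\le e^\Theta+S/2.
$$
If $x\in\cC$, choose $R$ as in (ii) such that every $v$ with $\|v-x\|=R+1$ is at distance at least $R_1$ from $\cC$. This is possible because each of the boxes forming $\cC$ excludes at most $3R_1$ values of $R$. Such a point $v$ lies in the same ball of radius $R_2$ as $x$, so $U(v)=U(x)+R_1$. Applying \eqref{poisson} in $B(x,R)\cap\Lambda$, we get
$$
S\le\exp(2R_2+\ell^{2d+5})+(2R+1)^d\exp(\ell^{2d+5}-m'R_1)\,S.
$$
Since $m'R_1\ge\ell^{2d+5+3/4}/2$, the coefficient of $S$ is at most $1/2$.

In both cases $S\le e^{3R_2}$. By \eqref{Ubound}, for every $x\in\Lambda$,
$$
|G_\Lambda(x,y)|\le\exp\big((4K+5)R_2-m'|x-y|\big).
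$$
As $(4K+5)R_2\le\ell^{2d+7}\le r^{1/2}$ and $m'\ge m+r^{-1/4}$, the box $\Lambda$ is good.
\end{proof}

At a real energy $E$, we call a box good if $E$ is not an eigenvalue of $H_B$ and \eqref{good} holds with $z=E$.

\begin{cor}\label{c:all}
Under the assumptions of Theorem~\ref{t:unif}, for every $Q$ there is $C_Q<\infty$ such that $\fp(\ell)\le C_Q\ell^{-Q}$ for all $\ell$. The bound is uniform over the parameters in \eqref{param}, and it also holds for $\eta=0$.
\end{cor}

\begin{proof}
Let $\ell_0=\lceil J^{-8}\rceil$. If $J_0$ is small enough, Corollary~\ref{c:initial} gives $\fp(\ell)\le\ell^{-Q_0}$ for $\ell_0\le\ell\le\ell_0^A$, and Proposition~\ref{p:step} applies with $Q=Q_0$ to every $\ell\ge\ell_0$. Taking $\ell=\lfloor r^{1/A}\rfloor$, we obtain by induction that $\fp(r)\le r^{-Q_0}$ for all $r\ge\ell_0$. One more application of Proposition~\ref{p:step} gives any exponent $Q$ for large $r$.

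A box that is not good at $E$ is not good at $E+i\eta$ for all small $\eta>0$. The case $\eta=0$ thus follows from Fatou's lemma.
\end{proof}

\section{Decay of the eigenfunctions}\label{s:loc}

We now pass from one energy to all energies at once, in two steps as in \cite{BK,GK2}. Fix $E_1\in[0,J^-)$, and let
$$
\mathcal I=[0,E_1],\qquad m=\sqrt{2d(J^--E_1)}>0.
$$
Corollary~\ref{c:all} holds with this $m$ at every energy of $\mathcal I$. Constants may now depend on $m$ and $\nu$.

\begin{prop}\label{p:dicho}
For large $L$, there is an event $\mathcal E_L$, with $\P[\mathcal E_L^c]\le C_QL^{-Q}$ for every $Q$, on which the following holds. If $E\in\mathcal I$, $H\psi=E\psi$, $|\psi(x)|\le(1+|x|)^d$ for all $x$, and $|\psi(0)|\ge\exp(-L^{1/5})$, then
$$
|\psi(x)|\le e^{-m|x|+CL}\quad\text{whenever }\lceil|x|^{1/2}\rceil=L.
$$
\end{prop}

\begin{proof}
Call $x$ \emph{$\ell$-regular} for $E$ if $B(x,\ell)$ is good at some $E'\in\mathcal I$ with $|E-E'|\le e^{-2d\ell}$. In this case, we apply \eqref{poisson} at the energy $E'$ with the source $(E-E')\psi$. For large $\ell$, this gives
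\begin{equation}\label{regular}
|\psi(x)|\le\zeta\max_{\|v-x\|\le\ell+1}e^{-m|v-x|}|\psi(v)|,\qquad\zeta=e^{-\ell^{3/4}/2}.
\end{equation}

\emph{Step 1: $E$ is close to the spectrum of a finite box.} Let $\ell=\lfloor L^{1/3}\rfloor$, and fix an $e^{-2d\ell}$-net of $\mathcal I$ with at most $2e^{2d\ell}$ points. At a given energy, the probability that at least $L^{1/2}$ of the boxes $B(x,\ell)$, $x\in B(0,L)$, are disjoint and not good is at most
$$
\big((2L+1)^d\,\fp(\ell)\big)^{L^{1/2}}\le\exp(-L^{1/2}).
$$
Except with probability $\exp(-L^{1/2}/2)$, this happens at no point of the net. Then, for every $E\in\mathcal I$, the sites of $B(0,L)$ that are not $\ell$-regular are covered by at most $L^{1/2}$ boxes of radius $2\ell$. Hence there is $R\in[L/2,L-1]$ such that all sites with $\|x\|\in\{R,R+1\}$ are $\ell$-regular.

By \eqref{regular}, we have $|\psi|\le\exp(-L^{1/4}/3)$ on these two layers. The function $(H_{B(0,L)}-E)(\psi\1_{B(0,R)})$ is supported on them and obeys the same bound. Since $|\psi(0)|\ge\exp(-L^{1/5})$, we deduce that
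\begin{equation}\label{close}
\dist\big(E,\sigma(H_{B(0,L)})\big)\le\exp(-L^{1/4}/5).
\end{equation}

\emph{Step 2: a large annulus is regular.} Let now $\ell=\lfloor L^{1/5}\rfloor$. For each eigenvalue of $H_{B(0,L)}$, consider the closest point $E'$ of $\mathcal I$. These energies are independent of the potential outside $B(0,L)$. By Corollary~\ref{c:all} and a union bound, except with probability $C_QL^{-Q}$, every box $B(v,\ell)$ with $2L\le\|v\|\le L^3$ is good at every such $E'$. We let $\mathcal E_L$ be the intersection of this event with that of Step 1. On $\mathcal E_L$, by \eqref{close}, every site of this annulus is $\ell$-regular for $E$.

Let $\lceil|x|^{1/2}\rceil=L$, and consider the maximum of $v\mapsto e^{-m|v-x|}|\psi(v)|$ over $B(0,L^3+\ell+1)$. It is positive and at least $|\psi(x)|$. By \eqref{regular}, it is not attained in the annulus. It is thus attained at a point with $\|v\|<2L$ or $\|v\|>L^3$. In both cases, the polynomial bound on $\psi$ shows that it is at most $e^{-m|x|+CL}$.
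\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unif}]
By the Borel--Cantelli lemma, almost surely, $\mathcal E_L$ occurs for all large $L$, and so does each of its translates. Let $\psi\ne0$ solve $H\psi=E\psi$ with $E\in\mathcal I$ and $|\psi(x)|\le C(1+|x|)^d$. We move the origin to a site where $\psi$ does not vanish, and normalize $\psi$. Proposition~\ref{p:dicho} then gives
$$
\limsup_{|x|\to\infty}|x|^{-1}\log|\psi(x)|\le-m.
$$
By Schnol's theorem (see \cite[Chapter~7]{Ki}), such a solution exists for spectrally almost every $E$. Spectrally almost every point of $\mathcal I$ is therefore an eigenvalue, and the spectrum in $\mathcal I$ is pure point. Letting $E_1$ range over the rationals of $[0,J^-)$ proves (1) and (2).

For (3), we argue as in \cite{GK1}. Let $(\psi_j)$ be an orthonormal basis of eigenfunctions for the spectral subspace of $\mathcal I$, and let
$$
\alpha_j^2=\sum_x(1+|x|)^{-2d}|\psi_j(x)|^2,\qquad\text{so that}\qquad\sum_j\alpha_j^2\le C.
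$$
Let $L=\lceil|x|^{1/2}\rceil$ be large. We apply Proposition~\ref{p:dicho} to $\psi_j/\alpha_j$. Whether or not its assumption at the origin is satisfied, we have on $\mathcal E_L$
$$
|\psi_j(0)\psi_j(x)|\le\alpha_j^2(1+|x|)^d\exp(-L^{1/5}).
$$
Off $\mathcal E_L$, we use $\sum_j|\psi_j(0)\psi_j(x)|\le1$. Hence $\E\sum_j|\psi_j(0)\psi_j(x)|$ decays faster than any power of $|x|$, which implies (3).
\end{proof}

\section{The Lifshitz regime ends at the threshold}\label{s:ids}

We prove Theorem~\ref{t:ids} for every law $\nu$ with $J$ small enough; neither \eqref{nondeg} nor \eqref{tails} is used. Recall that $N(E)$ is the limit, along large cubes $\Lambda$, of the expected number of eigenvalues of $H_\Lambda$ in $[0,E]$ divided by $|\Lambda|$. Let $R=\lceil1/J\rceil$.

\subsection{Below the threshold}
Choose functions $\xi_j$, $j\in\Z^d$, supported in $B(Rj,R)$, with Lipschitz constant at most $C/R$, and such that $\sum_j\xi_j^2=1$. For finitely supported $f$,
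$$
\langle f,Hf\rangle\ge\sum_j\langle\xi_jf,H\xi_jf\rangle-CJ^2\langle f,f\rangle.
$$
Call $B(Rj,R)$ exceptional if its smallest eigenvalue is less than $J-J^{1+\theta}/2$. If $f\ne0$ vanishes on all exceptional boxes, then $\langle f,Hf\rangle>J^-\langle f,f\rangle$. By the min-max principle, the number of eigenvalues of $H_\Lambda$ in $[0,J^-]$ is at most the number of sites of $\Lambda$ that lie in an exceptional box. Proposition~\ref{p:super} now gives
$$
N(J^-)\le3^d(2R+1)^d\exp(-2J^{-\theta})\le\exp(-J^{-\theta}).
$$

\subsection{Above the threshold}
We use a trial function similar to the supersolution. With $g$ as in Section~\ref{s:initial}, let
$$
\td t_x=\big(g(0)+1/W(x)\big)^{-1},\qquad\td J=\E[\td t_0],\qquad u=(1-g*\td t\,)_+.
$$
Terms involving $1/W(x)$ are read as $0$ when $W(x)=0$, as is $\td t_x$. By \eqref{gest}, $\td J\le J(1+CJ^{3/8})$. Moreover, $0\le u\le1$ and
$$
\E[u(0)^2]\ge1-2n\td J\ge1-CJ^{1/4}.
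$$
Since $u(0)\le1-g(0)\td t_0$, we have $W(0)u(0)^2\le\td t_0^{\,2}/W(0)$. Write $\nabla_a$, $1\le a\le d$, for the forward differences. By independence and \eqref{gid},
$$
\frac1{2d}\sum_a\E\big[(\nabla_au(0))^2\big]\le\operatorname{Var}(\td t_0)\,\langle g,-\triangle g\rangle\le g(0)\,\E[\td t_0^{\,2}].
$$
By the definition of $\td t_0$, the expectations of these two bounds add up to $\td J$.

Take a deterministic $\varphi$ supported in $B(0,R)$, with $\langle\varphi,\varphi\rangle=1$ and $\langle\varphi,-\triangle\varphi\rangle\le CJ^2$, and let $f=\varphi u$. We have
$$
(\nabla_af)^2\le(1+J^{1/2})\varphi^2(\nabla_au)^2+(1+J^{-1/2})(\nabla_a\varphi)^2,
$$
and hence $\E\langle f,Hf\rangle\le J+CJ^{5/4}$. The variable
$$
Y=(J+J^{1+\theta})\langle f,f\rangle-\langle f,Hf\rangle
$$
thus satisfies $\E[Y]\ge J^{1+\theta}/2$ and $Y\le2J$. It follows that $\P[Y>0]\ge J^\theta/4$, and on this event $\lambda(B(0,R))<J+J^{1+\theta}$. The translates of $B(0,R)$ by $(2R+2)\Z^d$ are pairwise non-adjacent. The min-max principle therefore gives
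$$
N(J+J^{1+\theta})\ge\tfrac14J^\theta(2R+2)^{-d}\ge J^{d+1}.
$$

\section{Scaled potentials and extensions}\label{s:ext}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\nu$ be the law of $\beta V$, so that $J=J_\beta\to0$. For $\beta\le1$, \eqref{tails} follows from \eqref{logmom} with constants independent of $\beta$. It remains to check \eqref{nondeg}.

Assume first that $\E[V]<\infty$. Then $J\le\beta\,\E[V]$, so $J^2/\beta\to0$. As $\mu$ is not a Dirac mass, it charges two intervals at positive distance from each other. For small $\beta$, an interval of length $2J^2/\beta$ misses one of them, which gives \eqref{nondeg}.

Assume now that $\E[V]=\infty$. Then $J/\beta\to\infty$, so $\nu([0,J/4])\to1$. Since $t(w)\le\min(w,1)$, we also have $\nu((J/2,\infty))\ge J/2$. An interval of length $2J^2$ misses one of these two sets, and \eqref{nondeg} holds again. Theorem~\ref{t:unif} thus applies.
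\end{proof}

The uniform statement also covers obstacles of fixed height and low density. The threshold is then the density multiplied by the capacity of one obstacle.

\begin{cor}
Let $v>0$, and let $W$ equal $v$ with probability $p$ and $0$ otherwise. For small enough $p$, the conclusions of Theorem~\ref{t:main} hold for $-\triangle+W$, with
$$
J=\frac{p\,q_d\,v}{q_d+v}.
$$
\end{cor}

\begin{proof}
For small $p$, we have $2J^2<v$ and $J^2\le\min(p,1-p)$, which gives \eqref{nondeg}. Condition \eqref{tails} is clear.
\end{proof}

Finally, a regular law allows much heavier tails.

\begin{prop}\label{p:density}
Theorem~\ref{t:main} remains true if, instead of \eqref{logmom}, we assume that $\mu$ has a bounded density and that $\int(\log\log(3+z))^{51d}\,\d\mu(z)<\infty$.
\end{prop}

\begin{proof}
Conditions \eqref{nondeg} and \eqref{tails} were only used to prove Proposition~\ref{p:wegner}. Here, Wegner's estimate (see \cite[Chapter~5]{Ki}) gives
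$$
\P[\max|G_\Lambda|>s]\le\frac{C_\mu|\Lambda|}{\beta s}\qquad(s>0).
$$
The conclusion of that proposition thus holds for every large $\ell\ge\log(1/\beta)$.

In the proof of Corollary~\ref{c:all}, we may start the induction at $\ell_0=\lceil\exp(J^{-\theta/2})\rceil$, since Corollary~\ref{c:initial} still gives $\fp(\ell)\le\ell^{-Q_0}$ for $\ell_0\le\ell\le\ell_0^A$. By the moment assumption,
$$
J\le\sqrt\beta+\mu\big((\beta^{-1/2},\infty)\big)\le C_\mu\big(\log\log(1/\beta)\big)^{-51d}.
$$
As $51d\,\theta/2>1$, we have $\ell_0\ge\log(1/\beta)$ for small $\beta$. The rest of the argument is unchanged.
\end{proof}

\end{document}
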